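\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HS}{\mathfrak{S}^2}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hw}{\widehat{w}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Large Time Behavior of the Fermi Sea\\ in the Presence of Zero Sound}
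\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Fermi sea is asymptotically stable for the three dimensional Hartree equation with a class of repulsive short range interactions, which contains the contact and Yukawa interactions of every strength. For these interactions the Penrose condition always fails because of Landau's zero sound, an undamped and gapless wave that does not disperse to leading order. We show that every small perturbation with two angular derivatives splits into free particles and a free sound wave. For the Hartree--Fock equation with spin and contact interaction, we obtain the same result up to the Stoner threshold, beyond which the Fermi sea is linearly unstable. The proof combines Pauli blocking with spherically averaged Strichartz estimates in which time is integrated first.
\end{abstract}

\tableofcontents

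\section{Introduction}

We study the Hartree equation
\begin{equation}\label{eq:H}
\begin{cases}
i\partial_t\gamma=[-\Delta+V,\gamma],\\
V=w\star\rho[\gamma-\Pi],\\
\gamma_{\vert t=0}=\Pi+Q_0,
\end{cases}
\qquad \Pi=\one(-\Delta\le 1),
\end{equation}
for an operator $\gamma(t)$ on $L^2(\RR^3)$, where $\rho[Q](x)=Q(x,x)$. It describes infinitely many fermions with pair interaction $w$ near the Fermi sea $\Pi$, their equilibrium at zero temperature. Any other Fermi momentum is reduced to $1$ by rescaling $w$. The contact interaction $\hw\equiv g$ gives the cubic Schr\"odinger system. The Yukawa interaction $\hw=g/(m^2+|k|^2)$ is the static limit of a Klein--Gordon field.

The problem of return to equilibrium for states $f(-\Delta)$ was formulated by Lewin and Sabin \cite{LS1,LS2}. Global well-posedness for large perturbations is proved in \cite{LS1,CHP1,HH}. Scattering near sufficiently regular equilibria is proved in \cite{LS2,CHP2,CdS}, and in the presence of an exchange term in \cite{CDSM,NY2}. Hadama \cite{Ha1,Ha2} was able to include the Fermi sea itself. These scattering results invert the linear response under a Penrose condition, which asks that the dielectric function stay away from zero.

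If the dielectric function has real zeros, the gas carries an undamped wave, and its interaction with the particles must be controlled for all time. Nguyen and You \cite{NY1} analyzed this situation at the linear level for the Coulomb potential, where the wave is a plasmon of Klein--Gordon type that survives up to a threshold frequency; see also \cite{BGLN}. As a model for the nonlinear problem, You \cite{You} proved small data scattering for the Klein--Gordon--Schr\"odinger system, and Borges and Chan \cite{BC} treated rough radial data.

At zero temperature an undamped wave needs no long range force. Write $r=|k|$, and let $e(r)=r^2+2r$ be the largest energy of a particle-hole pair of momentum $k$. For $\omega\ge e(r)$, the dispersion relation of the linearized equation is
\begin{equation}\label{eq:disp}
\frac{r^2\,\hw(r)}{4\pi^2}\int_{-1}^1\frac{(1-x^2)\,dx}{(\omega-2xr)^2-r^4}=1 .
\end{equation}
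If $\hw$ is continuous and $\hw(0)>0$, the left side at $\omega=e(r)$ diverges as $r\to0$. So \eqref{eq:disp} has a real root $\omega=\Omega(r)$ for all small $r$, however weak the interaction. This is Landau's \emph{zero sound} \cite{La}. The Penrose condition therefore excludes every nontrivial integrable $w\ge0$, as well as the repulsive contact interaction. To our knowledge, asymptotic stability of the Fermi sea was open for all of them.

In this paper we prove stability in the presence of zero sound. There are three obstacles. First, $\Omega(r)=c_0r+O(r^3)$ has no gap, so three sound waves can resonate. To leading order they obey a quadratic wave equation in three dimensions, a type of equation whose small solutions can blow up \cite{Jo}. Second, the sound branch ends on the particle-hole continuum, where the dielectric function has a logarithmic singularity. Third, the jump at the Fermi surface leaves little regularity in momentum for the weighted estimates of the space-time resonance method used in \cite{You}.

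\subsection{Main result}
We assume that $\hw$ is radial and satisfies one of the following conditions.
\begin{itemize}
\item[(R)] $\hw$ is real analytic on $\RR^3$, positive, and nonincreasing in $r$. Then \eqref{eq:disp} has a root $\Omega(r)$ exactly for $0<r\le k_c$, for some threshold $k_c$. We require that $\Omega'\neq0$ on $(0,k_c)$.
\item[(A)] $\hw$ is continuous, $\hw\le0$, and $\inf\hw>-4\pi^2$.
\end{itemize}
By Lemma \ref{lem:D}, the requirement on $\Omega'$ holds if $r^2\hw(r)$ is nondecreasing on $(0,k_c)$. Thus (R) covers the contact and Yukawa interactions and their finite sums, with arbitrary positive couplings. Since $k_c\to0$ with the coupling, it also covers every analytic, positive, nonincreasing $\hw$ at weak coupling.

A \emph{solution} of \eqref{eq:H} is a real $V\in L^2_{\rm loc}([0,\infty);H^1)$ such that $\gamma=U(\Pi+Q_0)U^*$ satisfies $V=w\star\rho[\gamma-\Pi]$, where $U(t)$ is the propagator of $-\Delta+V$. For $\phi\in L^2$ with Fourier support in $\{r\le k_c\}$, the \emph{free sound wave} with amplitude $\phi$ is the solution $Q_\phi$ of the linearized equation given in \eqref{eq:Qphi}. Its potential is $V_\phi=2\Re e^{-it\Omega(|\nabla|)}\phi$. With $L=-ix\times\nabla$ and $\HS$ the Hilbert--Schmidt class, let
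\[
\|A\|_*=\sum_{|\alpha|\le2}\|\langle\nabla\rangle\operatorname{ad}_L^\alpha A\|_{\HS}.
\]

\begin{theorem}\label{thm:main}
Assume {\rm(R)} or {\rm(A)}. Let $Q_0=AB^*$ be self-adjoint, and let $\epsilon:=\|A\|_*\|B\|_*$ be sufficiently small. Then \eqref{eq:H} has a unique global solution, and
\[
\|V\|_{L^2_tH^1_x+L^4_tL^3_x}\lesssim\epsilon .
\]
There are $Q_\infty\in\HS$ and a free sound wave $Q_\phi(t)\in\HS$ such that, as $t\to\infty$,
\begin{equation}\label{eq:scat}
\big\|\gamma(t)-\Pi-Q_\phi(t)-e^{it\Delta}Q_\infty e^{-it\Delta}\big\|_{\HS}+\|V(t)-V_\phi(t)\|_{L^2}\longrightarrow0 .
\end{equation}
Under {\rm(A)} there is no sound wave. Under {\rm(R)} there are arbitrarily small data with $0\le\Pi+Q_0\le1$ for which $\phi\ne0$, so that $\|V(t)\|_{L^2}$ does not tend to zero.
\end{theorem}

No symmetry and no neutrality are assumed. Every small self-adjoint $Q_0$ with Schwartz kernel is allowed: take $A=(-\Delta+|x|^2)^{-m}$ and $B=Q_0A^{-1}$ with $m$ large. We do not obtain pointwise decay rates, and we do not treat branches with a point of zero group velocity.

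Case (A) lies in the Penrose regime of \cite{Ha1}. We include it because it is needed for the Hartree--Fock equation of spin $\frac12$ fermions with contact interaction,
\begin{equation}\label{eq:HF}
i\partial_t\gamma=[-\Delta+V,\gamma],\qquad V=g\big((\operatorname{tr}\rho)I-\rho\big),\qquad \rho=\rho[\gamma-\Pi].
\end{equation}
Here $\gamma$ acts on $L^2(\RR^3;\mathbb C^2)$ and $\rho$ is a $2\times2$ matrix.

\begin{theorem}\label{thm:HF}
If $0<|g|<4\pi^2$, then Theorem \ref{thm:main} holds for \eqref{eq:HF}, with the sound branch of $\hw\equiv|g|$ and a matrix amplitude $\phi$. This amplitude is a multiple of $I$ if $g>0$, and is trace free if $g<0$. If $|g|>4\pi^2$, the linearized equation has exponentially growing solutions.
\end{theorem}

With $g=8\pi a$, the value $g=4\pi^2$ is Stoner's threshold $k_Fa=\pi/2$ for ferromagnetism.

The use of angular regularity to enlarge the Strichartz range comes from work on the Zakharov system \cite{GLNW} and on the Gross--Pitaevskii equation \cite{GHN}; see also \cite{CH}. The Gross--Pitaevskii results \cite{GNT,GHN} are the bosonic counterparts of Theorem \ref{thm:main}. Our Lemma \ref{lem:Str} is a variant of the estimates of \cite{GLNW,GHN} that treats $|x|$ as the evolution variable. It needs no sign condition on $\Omega''$. It also gains a power of the width of the frequency shell, which pays for the degeneracies at $r=0$, at inflection points, and at $k_c$. The splitting \eqref{eq:split} relative to $\Pi$ goes back to \cite{FLLS,LS1}, and estimates like \eqref{eq:Kato} are used in \cite{LS2,CHP2,Ha1}.

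\subsection{Organization of the paper}
Section \ref{sec:prelim} reduces \eqref{eq:H} to an equation for $V$, describes the sound branch, and proves the linear estimates. Section \ref{sec:iter} introduces the norms and deduces Theorem \ref{thm:main} from two propositions. These are proved in Section \ref{sec:S} for the particles and in Section \ref{sec:sound} for the sound wave. Section \ref{sec:HF} treats \eqref{eq:HF}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Quadratic variation}
Functions may take values in a Hilbert space. We write $\widehat u=\int e^{-ik\cdot x}u\,dx$ and $\widetilde u=\int e^{i\omega t}\widehat u\,dt$, and $P_N$ denotes the Littlewood--Paley projection to $r\sim N$.

For a real radial symbol $\theta$, let $\|u\|_{\cV_\theta}$ be the supremum plus the $2$-variation, in $L^2_x$, of the right continuous profile $e^{it\theta(|\nabla|)}u(t)$. We write $\cV_S$ when $\theta=r^2$, and call $|\omega-\theta(r)|$ the modulation. Properties (V1)--(V3) are standard, see \cite{HHK}.
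\begin{itemize}
\item[(V1)] Profiles have limits as $t\to\pm\infty$. Restriction to a time interval is bounded on $\cV_\theta$. Estimates for free waves in $L^p_tL^q_x$ or $L^q_xL^p_t$ with $2<p,q<\infty$ extend to $\cV_\theta$. In particular $\cV_S\subset L^4_tL^3_x$.
\item[(V2)] Smooth modulation cutoffs are bounded on $\cV_\theta$. The part of $u$ with modulation $\gtrsim\mu$ has $L^2_{t,x}$ norm $\lesssim\mu^{-1/2}\|u\|_{\cV_\theta}$. If $u$ has modulation $\lesssim\mu$, then $\|u\|_{\cV_\theta}\lesssim\mu^{1/2}\|u\|_{L^2_{t,x}}$.
\item[(V3)] $\|\int_{-\infty}^te^{-i(t-s)\theta}F\,ds\|_{\cV_\theta}\lesssim\sup|\int\langle F,Y\rangle dt|$, where $\|Y\|_{\cV_\theta}\le1$ and the profile of $Y$ is a compactly supported step function.
\item[(V4)] Let $u$ have modulation $\le\mu$. Let $b(\omega,k)$ be an operator valued multiplier, holomorphic and bounded by $K$ on $|\omega-\theta|\le2\mu$. Then $\|bu\|_{\cV_\theta}\lesssim K\|u\|_{\cV_\theta}$, and $bu-b(\theta,k)u\to0$ in $L^2$ as $t\to\pm\infty$.
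\end{itemize}
To prove (V4), expand $b$ in powers of $\omega-\theta$. The coefficients are bounded by $K(2\mu)^{-j}$, and Bernstein's inequality in time gives $\|(\omega-\theta)^ju\|_{\cV_\theta}\le\mu^j\|u\|_{\cV_\theta}$. For $j\ge1$, the multiplier $(\omega-\theta)^j$ convolves the profile with an integrable kernel of mean zero, so the result tends to zero at $\pm\infty$.

\subsection{Setup}
For an operator valued function $Q(t)$, the \emph{left wave} $u_Q$ is the kernel of $Q(t)e^{it\Delta}$, viewed as an $L^2_y$ valued function of $(t,x)$. The \emph{right wave} is $u_{Q^*}$. We put $\|Q\|_{\cV_S}=\|u_Q\|_{\cV_S}$, which also equals $\|u_{Q^*}\|_{\cV_S}$. For any norm $X$ on operators, $X^1$ denotes the sum of the norms of $Q$, $\nabla Q$ and $Q\nabla$. For a wave $u$ it denotes the sum of the norms of $u$ and $\nabla u$. For real $V$ we have
\begin{gather}
\operatorname{Tr}(Y^*VQ)=\int V\langle u_Q,u_Y\rangle\,dx,\qquad
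\overline{\operatorname{Tr}(Y^*QV)}=\int V\langle u_{Q^*},u_{Y^*}\rangle\,dx,\label{eq:trace}\\
\nabla[V,Q]=[V,\nabla Q]+(\nabla V)Q,\qquad [V,Q]\nabla=[V,Q\nabla]+Q(\nabla V).\label{eq:Leib}
\end{gather}

Let $Q(k,\xi)$ be the momentum kernel of $Q$ at the point $(\xi_+,\xi_-)$, where $\xi_\pm=\xi\pm k/2$. Then $\widehat{\rho[Q]}(k)=\int Q(k,\xi)\,d\xi$, and $[-\Delta,\cdot]$ is multiplication by $2\xi\cdot k$. The commutator $[V,\Pi]$ has kernel $n\widehat V(k)$, where
\[
n(k,\xi)=(2\pi)^{-3}\big(\one_{|\xi_-|\le1}-\one_{|\xi_+|\le1}\big).
\]
Let $\Lambda_k=\{\xi:n\ne0\}$. Multiplication by $\one_\Lambda=\one_{\Lambda_k}(\xi)$ takes the off-diagonal part of an operator with respect to $\Pi$. The slice $\Lambda_k\cap\{\xi\cdot k=ry\}$ has area $\pi|a_r(y)|$, where
\[
a_r(y)=\big(1-(y-\tfrac r2)^2\big)_+-\big(1-(y+\tfrac r2)^2\big)_+ .
\]
This function is odd, nonnegative for $y\ge0$, and supported in $2r|y|\le e(r)$. On its support,
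\begin{equation}\label{eq:a}
|a_r(y)|\lesssim\min\{r,\ (e(r)-2ry)/r\}.
\end{equation}

Let $\sigma(k,\xi)$ be a rotation invariant symbol with $|\sigma|\lesssim\one_\Lambda$. We denote by $\cR_\sigma W$ the solution $X$ of
\[
(i\partial_t-2\xi\cdot k)X=\sigma\widehat W
\]
that tends to zero as $t\to-\infty$, and by $\cR_\sigma^+W$ the one that tends to zero as $t\to+\infty$. We put $\cR=\cR_n$. For an interval $I$, Plancherel's theorem in the variable $2ry$ gives
\[
\Big\|\int_Ie^{2it\xi\cdot k}\sigma\widehat W\,dt\Big\|_{L^2_{k,\xi}}^2\lesssim\sup\frac{|a_r(y)|}{r}\,\|W\|^2_{L^2(I\times\RR^3)},
\]
where the supremum is over the slices that meet the support of $\sigma$. Summing over disjoint intervals, we get
\begin{equation}\label{eq:Kato}
\|\cR_\sigma W\|_{\cV_S}^2+\|\cR^+_\sigma W\|_{\cV_S}^2\lesssim\sup\frac{|a_r(y)|}{r}\,\|W\|_{L^2_{t,x}}^2\lesssim\|W\|_{L^2_{t,x}}^2 .
\end{equation}
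The absence of a loss at low frequency expresses Pauli blocking. Since $|\xi_\pm|\le1+r$ on $\Lambda_k$, the same bound holds from $L^2_tH^1_x$ to $\cV_S^1$.

All unknowns are extended by zero to $t<0$. Let $\cI F=-i\int_0^te^{i(t-s)\Delta}F(s)e^{-i(t-s)\Delta}ds$.

\begin{lemma}\label{lem:local}
Let $V\in L^2([0,T];H^1)$ be real. Then the propagator $U$ is unitary, and $Q=U\Pi U^*-\Pi$ is the unique solution in $\cV_S([0,T])$ of
\begin{equation}\label{eq:Q}
Q=\cR V+\cI[V,Q].
\end{equation}
With $\Pi^\perp=1-\Pi$, the operator $\gamma=U(\Pi+AB^*)U^*$ satisfies $\gamma-\Pi=\cR V+Z+M$, where
\begin{equation}\label{eq:split}
Z=\one_\Lambda\cI[V,Q],\qquad M=(\Pi^\perp Q)(\Pi^\perp Q)^*-(\Pi Q)(\Pi Q)^*+(UA)(UB)^* .
\end{equation}
Equation \eqref{eq:H} has at most one solution on $[0,T]$.
\end{lemma}

\begin{proof}
The inequalities of H\"older and Sobolev give
\begin{equation}\label{eq:Holder}
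\begin{split}
\|Vu\|_{L^{4/3}_tL^{3/2}_x}&\lesssim\|V\|_{L^2_tH^1_x}\|u\|_{L^4_tL^3_x},\\
\|(\nabla V)u\|_{L^{4/3}_tL^{3/2}_x}&\lesssim\|V\|_{L^2_tH^1_x}\|u\|_{L^4_tL^6_x}\lesssim\|V\|_{L^2_tH^1_x}\|u\|_{L^4_tW^{1,3}_x}.
\end{split}
\end{equation}
We use these with \eqref{eq:trace}, \eqref{eq:Leib}, \eqref{eq:Kato} and (V3). On intervals where $V$ is small, \eqref{eq:Q} and the equation for $UA$ are then solved by contraction in $\cV_S$ and in $\cV_S^1$. The solutions are locally Lipschitz in $V$. For bounded $V$, unitarity and the formula for $Q$ follow from the Dyson series, and the general case follows by approximation.

Since $\Pi+Q$ is a projection, $\Pi^\perp Q\Pi^\perp=\Pi^\perp Q^2\Pi^\perp$ and $\Pi Q\Pi=-\Pi Q^2\Pi$. As $\cR V$ is off-diagonal, this proves \eqref{eq:split}.

Next, $|\Lambda_k|\lesssim1$ and $\nabla\rho[X]=\rho[\nabla X-X\nabla]$. Hence
\begin{equation}\label{eq:dens}
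\|\rho[\one_\Lambda X]\|_{L^2}\lesssim\|X\|_{\HS},\qquad
\|\rho[u_1u_2^*]\|_{L^2_tH^1_x}\lesssim\sum_{i\ne j}\|u_i\|_{L^4_tW^{1,3}_x}\|u_j\|_{L^4_tL^6_x}.
\end{equation}
Suppose that two solutions agree up to time $t_0$, and let $I=[t_0,t_0+\tau]$ with $\tau\le1$. We have $\|u\|_{L^4(I;L^6)}\lesssim\tau^{1/4}\|u\|_{L^\infty_tH^1_x}$. So \eqref{eq:dens} and the Lipschitz bounds give $\|V-V'\|_{L^2(I;H^1)}\lesssim\tau^{1/4}\|V-V'\|_{L^2(I;H^1)}$. Uniqueness follows.
\end{proof}

\subsection{Dispersion relation}
For $\Im\omega>0$ we have $\widetilde{\rho[\cR V]}=\widetilde V\int n\,(\omega-2\xi\cdot k)^{-1}d\xi$. Thus, for $V$ of at most polynomial growth in time, \eqref{eq:H} is equivalent to
\begin{equation}\label{eq:V}
D(\omega,r)\widetilde V=\hw\,\widetilde{S},\qquad S=S[V]:=\rho[Z+M].
\end{equation}
Here $D=1-\kappa(r)\ell_r(\omega/2r)$ is the dielectric function, $\kappa=\hw/16\pi^2$, and
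\[
\ell_r(s)=\frac1r\int\frac{a_r(y)}{s-y}\,dy=\frac{H(s-\frac r2)-H(s+\frac r2)}{r},\qquad H(s)=2s+(1-s^2)\log\frac{s+1}{s-1}.
\]
On $\Im s\ge0$, the function $H$ is bounded, tends to zero at infinity, and has modulus of continuity $\eta\log(1/\eta)$. Also $\ell_r(s)$ is the mean over $[s-\frac r2,s+\frac r2]$ of
\[
\ell_0(s)=-H'(s)=2s\log\frac{s+1}{s-1}-4 .
\]
In particular $\Re\ell_r\ge-4$ on the real axis, and hence above it. Under (A) this gives
\begin{equation}\label{eq:Penrose}
\Re D\ge1+\inf\hw/4\pi^2>0 .
\end{equation}
Under (R), the free sound wave is
\begin{equation}\label{eq:Qphi}
Q_\phi=X_\phi+X_\phi^*,\qquad X_\phi(t,k,\xi)=\frac{n(k,\xi)\,e^{-it\Omega(r)}\widehat\phi(k)}{\Omega(r)-2\xi\cdot k}.
\end{equation}
We fix $\delta=1/100$ and set
\[
z(r)=\Omega(r)-e(r),\qquad \mu(r)=r(k_c-r)^{1+\delta},\qquad d=\min\{1,\ ||\omega|-e(k_c)|+|r-k_c|\}.
\]

\begin{lemma}\label{lem:D}
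Assume {\rm(R)}.
\begin{enumerate}
\item[\rm(a)] The only zeros of $D(\cdot,r)$ in $\Im\omega\ge0$ are $\pm\Omega(r)$, for $r\le k_c$.
\item[\rm(b)] $\Omega$ is analytic on $[0,k_c)$, $\Omega'\sim1$, $z\gtrsim\mu$, and $\Omega''$ has finitely many zeros. Near $k_c$ we have $\Omega''\gtrsim1$ and $|\Omega''|+|\Omega'''|\lesssim(k_c-r)^{-C}$.
\item[\rm(c)] $(\omega-\Omega)/D$ is holomorphic and $O(r)$ on the disc $|\omega-\Omega|\le z/2$.
\item[\rm(d)] Fix $c>0$. For real $\omega$ we have $|D|\gtrsim d^{1+\delta}$, unless $r<k_c$ and $||\omega|-\Omega|<c\mu$.
\end{enumerate}
The requirement $\Omega'\ne0$ in {\rm(R)} holds if $r^2\hw$ is nondecreasing on $(0,k_c)$.
\end{lemma}

\begin{proof}
(a) Since $a_r$ is odd, $D=1-\int(\omega^2-\lambda^2)^{-1}dm_r(\lambda)$. The density of $m_r$ is a positive multiple of $\lambda a_r(\lambda/2r)$, and its support is $[e_-,e]$ with $e_-=(r^2-2r)_+$. So $\Im D\ne0$ if $\Im\omega^2\ne0$, or if $\omega$ is real and $e_-<|\omega|<e$. If $\omega^2\le e_-^2$, then $D>1$. For $\omega\ge e$, the function $1-D$ is the left side of \eqref{eq:disp}, and it decreases to zero. Finally,
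\[
D(e(r),r)=1-\kappa(r)\int_{-1}^1\frac{1+x}{1-x+r}\,dx
\]
increases from $-\infty$ to $1$ with positive derivative. Its zero is $k_c$. This proves (a). For $\omega_1\in\{e,\Omega\}$ we record the identity
\begin{equation}\label{eq:fact}
\omega^2D(\omega,r)-\omega_1^2D(\omega_1,r)=(\omega^2-\omega_1^2)\Big(1+\int\frac{\lambda^2\,dm_r(\lambda)}{(\omega^2-\lambda^2)(\omega_1^2-\lambda^2)}\Big).
\end{equation}

(b) The equation $\kappa(0)\ell_0(s)=1$ has a simple root $s_0>1$. By the implicit function theorem, $\Omega$ is analytic on $[0,k_c)$ and $\Omega'(0)=2s_0>2$. So $z\sim r$ away from $k_c$. Near $k_c$, \eqref{eq:fact} gives $z\lesssim|D(e,r)|\sim k_c-r$. The modulus of continuity of $H$ gives $|D(e,r)|=|D(\Omega,r)-D(e,r)|\lesssim z\log(1/z)$. Hence $z\gtrsim\mu$.

Put $E=\Omega(r)-2xr$, $\psi=E^2-r^4$, $f=1/(4r^2\kappa)$, and $[F]=\int_{-1}^1F\,(1-x^2)\psi^{-2}dx$. Then \eqref{eq:disp} reads $\int(1-x^2)\psi^{-1}dx=f$. Differentiating once and twice in $r$ gives
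\begin{align}
\Omega'\,[E]&=[2xE+2r^3]-\tfrac12f',\label{eq:O1}\\
\Omega''\,[E]&=[\psi'^2/\psi-E'^2+6r^2]-\tfrac12f''\ \ge\ 2r^2[1]-\tfrac12f''.\label{eq:O2}
\end{align}
The inequality follows from $\frac14\psi'^2=(EE'-2r^3)^2\ge\psi\,(E'^2-4r^2)$.

Since $E/\psi^2$ increases with $x$, we have $[xE]>0$. So \eqref{eq:O1} gives $\Omega'>0$ when $f'\le0$, which is the last claim of the lemma.

Now $\psi=(z+2r(1-x))(E+r^2)$. As $r\to k_c$, the total mass $[1]$ therefore tends to infinity and concentrates at $x=1$, where $E\to k_c^2$. Thus $\Omega'\to2+2k_c$ and $\liminf\Omega''>0$. It follows that $\Omega'\sim1$, and that the analytic function $\Omega''$ has finitely many zeros in $[0,k_c)$. The upper bounds follow from the identity in \eqref{eq:O2} and its derivative, because $[E]\gtrsim1$ and $\psi\gtrsim z\gtrsim\mu$ near $k_c$.

(c) On the disc, the numbers $\omega\pm\lambda$ have argument at most $\pi/6$ in modulus. So for $\omega_1=\Omega$ the last factor in \eqref{eq:fact} has real part at least $1$. Hence $|\omega-\Omega|/|D|\le|\omega|^2/|\omega+\Omega|\lesssim r$.

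(d) By symmetry let $\omega\ge0$. For $\omega\ge e$, \eqref{eq:fact} gives $|D|\ge|1-\Omega^2/\omega^2|$ if $r\le k_c$, and $D\ge1-e^2\omega^{-2}(1-D(e,r))$ if $r\ge k_c$. Both imply the claim, since $D(e,r)\gtrsim\min\{1,r-k_c\}$ in the second case.

Let $0\le\omega\le e$. For large $r$ we have $|D-1|\lesssim1/r$. As $r\to0$, $\ell_r\to\ell_0$ locally uniformly on $[0,1)$, where $\ell_0(0)=-4$ and $\Im\ell_0(s)=-2\pi s$. Also $\Re\ell_r(s)\to\infty$ as $(s,r)\to(1,0)$. So $|D|\gtrsim1$ for small $r$. By (a) and compactness, only a neighborhood of the threshold remains. There, with $\eta=e(r)-\omega$,
\[
|\Im D|\sim\eta,\qquad |D|\ge c'|r-k_c|-C\eta\log(1/\eta).
\]
Therefore $|D|\gtrsim(\eta+|r-k_c|)^{1+\delta}\gtrsim d^{1+\delta}$.
\end{proof}

\subsection{Frequency decomposition}
Let $\mathcal E$ consist of $0$, $k_c$ and the zeros of $\Omega''$. Partition $(0,k_c)\setminus\mathcal E$ into a family $\cJ$ of intervals of length at most $1$, with $|J|\sim\operatorname{dist}(J,\mathcal E)$. There are $O(1)$ intervals of each dyadic length.

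For $J\in\cJ$ we write $h=|J|$ and $N=\sup J$. Thus $r\sim N$ on $J$, with $N\sim h$ near $r=0$ and $N\sim1$ elsewhere. We set $\mu_J=c\inf_J\mu$, where $c$ is so small that $4\mu_J\le z$ on $J$. By Lemma \ref{lem:D}(b),
\begin{equation}\label{eq:curv}
|\Omega''|^{-1}+|\Omega''|+|\Omega'''|\lesssim h^{-C}\quad\text{on }J .
\end{equation}

\subsection{Angular regularity}
Let $G=SO(3)$, and give $H^2(G)$ the bi-invariant norm $\|(1-\Delta_G)\cdot\|_{L^2}$. Since $\dim G=3$, pointwise products and inner products of Hilbert space valued $H^2(G)$ functions are again in $H^2(G)$.

We identify a function $V(x)$ with the $H^2(G)$ valued function $x\mapsto(O\mapsto V(Ox))$. We identify an operator $Q$ with the $H^2(G;L^2_y)$ valued function $x\mapsto((O,y)\mapsto Q(Ox,Oy))$. \emph{From now on, all norms and inner products refer to these lifts.} They dominate the usual norms, and $\|A\|_{\HS}+\|\nabla A\|_{\HS}\sim\|A\|_*$. The estimates \eqref{eq:Kato}, \eqref{eq:Holder} and \eqref{eq:dens} remain valid.

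A function $f$ is \emph{equivariant} if $f(Ox)=\pi(O)f(x)$ for a unitary representation $\pi$ of $G$ on its target space. In that case $|f(x)|$ is radial. Lifts are equivariant, with $\pi$ acting by right translation in $O$ and by rotation in $y$. Gradients, taken as vector valued functions, and rotation invariant multipliers preserve equivariance. All functions below are equivariant, including the test functions in (V3).

\subsection{Linear estimates}
For dyadic $R\ge1$ let $\cA_R=\{R\le\langle x\rangle<2R\}$.

\begin{lemma}\label{lem:Str}
Let $J\subset[C_0^{-1},C_0]$ be an interval, and let $\theta\in C^3(J)$ satisfy $C_0^{-1}\le\theta'\le C_0$. Let $u=e^{\pm it\theta(|\nabla|)}u_0$, where $u_0$ is equivariant, has frequencies $r\in J$, and $\|u_0\|_{L^2}=1$. Then
\begin{equation}\label{eq:Stra}
\|u\|_{L^q_xL^p_t(\cA_R)}\lesssim|J|^{\frac12-\frac1p}R^{\frac3q-1},\qquad 2\le q<4,\quad p\ge2 .
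\end{equation}
If also $|\theta''|^{-1}+|\theta''|+|\theta'''|\le K$, then for absolute constants $c,C>0$,
\begin{equation}\label{eq:Strb}
\|u\|_{L^3_xL^p_t(\cA_R)}\lesssim K^CR^{-c},\qquad p\in\{\tfrac83,4\}.
\end{equation}
\end{lemma}

\begin{proof}
Since $|u(t,x)|$ is radial, it equals its $L^2$ average over the sphere of radius $\varrho=|x|$. Expand in spherical harmonics and in a basis of the target space. By Minkowski's inequality, it suffices to estimate $\varrho^{-1}T_\beta f$ uniformly in $\nu\in\{\frac12,\frac32,\dots\}$, where $\|f\|_{L^2(J)}=1$ and
\[
T_\beta f(t,\varrho)=\int_Je^{\pm it\theta(r)}\beta(r,\varrho)f(r)\,dr,\qquad \beta=\varrho^{1/2}J_\nu(r\varrho).
\]
For any amplitude $\beta$, the Hausdorff--Young inequality in $t$, H\"older's inequality in $r$ and Minkowski's inequality give
\begin{equation}\label{eq:HY}
\|T_\beta f\|_{L^q_\varrho L^p_t}\lesssim|J|^{\frac12-\frac1p}\sup_r\|\beta(r,\cdot)\|_{L^q_\varrho}.
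\end{equation}
For bounded $\varrho$ we have $|\beta|\lesssim\varrho$, which suffices. Let $\varrho\sim R\gg1$. We use the uniform bounds
\begin{gather*}
|J_\nu(x)|\lesssim|x^2-\nu^2|^{-1/4},\qquad\qquad |J_\nu(x)|\lesssim(\nu-x)^{-1}\quad(x<\nu),\\
J_\nu(x)=\sqrt{\tfrac2\pi}\,\frac{\cos\vartheta(x)}{(x^2-\nu^2)^{1/4}}+O\Big(\frac{\nu^2}{(x^2-\nu^2)^{7/4}}+\frac1x\Big)\quad(x>\nu+\nu^{1/3}),
\end{gather*}
where $\vartheta'(x)=(1-\nu^2/x^2)^{1/2}$. The first and third are in \cite[Section 2]{GLNW}, and are classical for bounded $\nu$. The second follows from one integration by parts in Schl\"afli's integral. The first bound gives $|\beta|\lesssim R^{1/4}|r\varrho-\nu|^{-1/4}$. So $\|\beta\|_{L^q_\varrho}\lesssim R^{1/q}$ for $q<4$, and \eqref{eq:Stra} follows.

For \eqref{eq:Strb} we must show that $\|T_\beta f\|_{L^3_\varrho L^p_t}\lesssim K^CR^{1/3-c}$. On $r\varrho>\nu$, define the radial velocity $v$ and a function $\Gamma$ by
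\[
v=\theta'(r)\sqrt{1-\frac{\nu^2}{r^2\varrho^2}},\qquad
\partial_r\log v=\frac{\theta''}{\theta'}\,\Gamma,\qquad
\Gamma=1+\frac{\theta'\nu^2}{r\theta''\,(r^2\varrho^2-\nu^2)} .
\]
For fixed $r$, the function $\Gamma$ is monotone in $\varrho$. Let $\lambda=R^{-c_1}$ with $c_1>0$ small. The condition $|\Gamma|\le2\lambda$ determines $r^2\varrho^2-\nu^2$ up to a factor $1+O(\lambda)$. It therefore confines $\varrho$ to an interval of length $O(\lambda R)$.

Let $\chi$ be smooth, equal to $0$ below $1$ and to $1$ above $2$. Put
\[
\alpha_\pm=\sqrt{\tfrac2\pi}\,\frac{\varrho^{1/2}}{(r^2\varrho^2-\nu^2)^{1/4}}\,\chi\Big(\frac{r\varrho-\nu}{\lambda R}\Big)\chi\Big(\pm\frac\Gamma\lambda\Big),\qquad
\beta_0=\beta-(\alpha_++\alpha_-)\cos\vartheta(r\varrho).
\]
For each $r$, the Bessel bounds give $|\beta_0|\lesssim R^{-1/2}\lambda^{-2}$ outside a set of measure $O(\lambda R)$. On that set, $|\beta_0|\lesssim R^{1/4}|r\varrho-\nu|^{-1/4}$. Hence $\|\beta_0\|_{L^3_\varrho}\lesssim R^{1/3}\lambda^{1/12}$, and \eqref{eq:HY} handles $\beta_0$.

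It remains to treat the operators $T$ with amplitude $\alpha e^{\pm i\vartheta(r\varrho)}$, where $\alpha\in\{\alpha_+,\alpha_-\}$. We have $|\alpha|+|\partial_r\alpha|\lesssim(K/\lambda)^C$. Plancherel's theorem in $t$ gives $\|Tf\|_{L^\infty_\varrho L^2_t}\lesssim(K/\lambda)^C$. The kernel of $TT^*$ is
\[
\int_Je^{\pm i(t-t')\theta(r)\pm i(\vartheta(r\varrho)-\vartheta(r\varrho'))}\alpha(r,\varrho)\alpha(r,\varrho')\,dr .
\]
In the variable $\theta(r)$, the first derivative of the phase is $\pm(t-t')\pm\int_{\varrho'}^\varrho v(r,s)^{-1}ds$. The second derivative is
\[
\mp\frac{\theta''}{\theta'^2}\int_{\varrho'}^{\varrho}\frac{\Gamma(r,s)}{v(r,s)}\,ds .
\]
Where the amplitude is nonzero, monotonicity shows that $\Gamma(r,s)$ has a fixed sign and modulus at least $\lambda$ for all $s$ between $\varrho'$ and $\varrho$. So the second derivative has modulus $\gtrsim\lambda K^{-1}|\varrho-\varrho'|$.

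Apply van der Corput's lemma on each interval where the amplitude is nonzero. The amplitude vanishes at all endpoints except those of $J$, so the kernel is bounded by $(K/\lambda)^C|\varrho-\varrho'|^{-1/2}$. The Hardy--Littlewood--Sobolev inequality then gives $\|Tf\|_{L^4_\varrho L^\infty_t}\lesssim(K/\lambda)^C$. By interpolation the same bound holds in $L^{16}_\varrho L^{8/3}_t$ and in $L^8_\varrho L^4_t$. Finally, H\"older's inequality yields $\|Tf\|_{L^3_\varrho L^p_t}\lesssim(K/\lambda)^CR^{1/3-1/16}$, which suffices for small $c_1$.
\end{proof}

For $q_-<3$ close to $3$, define $q_+\in(3,4)$ by $2/q_-+1/q_+=1$, and let
\[
\cZ=L^{q_-}_xL^{8/3}_t\cap L^{q_+}_xL^4_t\cap L^4_tL^3_x .
\]

\begin{corollary}\label{cor:Str}
One can fix $q_-$ so that
\begin{equation}\label{eq:Z}
\|u\|_{\cZ}\lesssim h^{1/10}\|u\|_{\cV_{\pm\theta}}
\end{equation}
holds in the following two cases.
\begin{enumerate}
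\item[\rm(i)] $\theta=\Omega$, and $u$ has frequencies in an interval $J\in\cJ$ of length $h$.
\item[\rm(ii)] $\theta=r^2$ or $\theta=e(r)$, and the frequencies of $u$ lie in an interval of length $O(h)$ inside a fixed compact subset of $(0,\infty)$.
\end{enumerate}
Moreover,
\begin{equation}\label{eq:Sch}
\|P_{>1/8}u\|_{L^{q_-}_xL^{8/3}_t}+\|P_{\le1}u\|_{L^{q_+}_xL^4_t}\lesssim\|u\|_{\cV_S}.
\end{equation}
\end{corollary}

\begin{proof}
By (V1) we may consider free waves of unit norm. In the setting of Lemma \ref{lem:Str}, the geometric mean of \eqref{eq:Stra} and \eqref{eq:Strb} gives, for $0<\eta<1$ and $p\in\{\frac83,4\}$,
\[
\|u\|_{L^3_xL^p_t(\cA_R)}\lesssim|J|^{(1-\eta)/8}K^{C\eta}R^{-c\eta}.
\]
Choose $q_-$ with $3/q_--1<c\eta$. H\"older's inequality on each $\cA_R$ and summation in $R$ bound the norms in $L^{q_-}_xL^{8/3}_t$ and in $L^3_xL^4_t\subset L^4_tL^3_x$. The norm in $L^{q_+}_xL^4_t$ is bounded by \eqref{eq:Stra}. Thus $\|u\|_\cZ\lesssim|J|^{(1-\eta)/8}K^{C\eta}$.

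For small $\eta$ this proves (ii). By \eqref{eq:curv} it also proves (i) when $N\sim1$. When $N\sim h$, apply it to $\Omega(Nr)/N$ on the interval $N^{-1}J$, again with $K\lesssim h^{-C}$. Undoing the scaling produces the factor $N^{3/2-3/q-1/p}\lesssim N^{1/8-c\eta}$ for each of the three pairs $(q,p)$. This proves (i) for small $\eta$.

For Schr\"odinger waves, parabolic scaling gives $\|P_Nu\|_{L^q_xL^p_t}\lesssim N^{3/2-3/q-2/p}$. The exponent is negative for $(q_-,8/3)$ and positive for $(q_+,4)$. Summation gives \eqref{eq:Sch}.
\end{proof}

\section{Nonlinear iterative scheme}\label{sec:iter}

\subsection{Norms}
A wave is \emph{fast} if it lies in $L^{q_-}_xL^{8/3}_t\cap L^4_tL^3_x$. It is \emph{slow} if it lies in $\cV_S$ and has frequencies $r\le1/4$. Let $\cW$ be the sum of these two Banach spaces. For operators, put
\[
\|Q\|_\cX=\|u_Q\|_\cW+\|u_{Q^*}\|_\cW .
\]
By \eqref{eq:Sch} we have $\cV_S+\cZ\subset\cW\subset L^4_tL^3_x$. Restriction to a time interval is bounded on $\cW$.

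Potentials are built from three kinds of \emph{blocks} $W$, each of which has a size $h$.
\begin{itemize}
\item \emph{Regular blocks} have $h=1$ and $\|W\|_{L^2_tH^1_x}\le1$.
\item \emph{Threshold blocks} have dyadic size $h\le h_0$. Here $\widetilde W$ is supported in $\{d\le h\}$ with $\omega$ of one sign, and $\|W\|_{L^2_{t,x}}\le h^{-1/2}$. We fix $h_0$ small enough that $|\omega|\ge r\sim k_c$ on the support.
\item \emph{Sound blocks} have size $h=|J|$ for some $J\in\cJ$. Here $\widetilde W$ is supported in $\{r\in J,\ |\omega\mp\Omega|\le\mu_J\}$, $\|W\|_{\cV_{\pm\Omega}}\le N^{1/2}$, and $W(t)\to0$ as $t\to-\infty$.
\end{itemize}
Under (A) we use only regular blocks. By (V2), a threshold block has norm $O(1)$ in $\cV_{\pm e}$. With the convention $N=1$ for threshold blocks, \eqref{eq:Z} gives
\begin{equation}\label{eq:block}
\|W\|_\cZ\lesssim N^{1/2}h^{1/10},\qquad |\omega|\ge r\sim N\ \text{ on }\operatorname{supp}\widetilde W,
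\end{equation}
for threshold and sound blocks.

Let $\cY$ be the space of sums $V=\sum_j\lambda_jh_j^\delta W_j$, where $W_j$ is a block of size $h_j$. The norm is the infimum of $\sum|\lambda_j|$. Blocks are bounded in $L^2_tH^1_x+L^\infty_tH^1_x$, so $\cY$ is a Banach space. It embeds in $L^2_tH^1_x+L^4_tL^3_x$. Let $\cY_0$ be the closed subspace of real functions that vanish for $t<0$.

Sources are measured by
\[
\|S\|_\cN=\|S\|_{L^2_tH^1_x}+\sup_Wh^{-1/20}\Big|\int\langle S,W\rangle\,dt\Big|,
\]
where $W$ ranges over the threshold and sound blocks that lie in $L^2_{t,x}$.

\subsection{Global existence}
Rescale the factors so that $\|A\|_*=\|B\|_*=\epsilon^{1/2}$. For small $V\in\cY_0$, let $\Phi(V)$ be the solution of $D\widetilde{\Phi}=\hw\,\widetilde{S[V]}$ that vanishes for $t<0$. It is real, because $S[V]$ is real and $D(-\bar\omega,r)=\overline{D(\omega,r)}$. Propositions \ref{prop:S} and \ref{prop:sound} below give
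\begin{equation}\label{eq:contr}
\begin{split}
\|\Phi(V)\|_\cY&\lesssim\epsilon+\|V\|_\cY^2,\\
\|\Phi(V)-\Phi(V')\|_\cY&\lesssim(\epsilon+\|V\|_\cY+\|V'\|_\cY)\|V-V'\|_\cY .
\end{split}
\end{equation}
For small $\epsilon$, the map $\Phi$ therefore has a fixed point with $\|V\|_\cY\lesssim\epsilon$. By \eqref{eq:V} it solves \eqref{eq:H}. It is the only solution by Lemma \ref{lem:local}.

\subsection{Scattering}
By Proposition \ref{prop:S}, the functions $Q-\cR V$, $UA$ and $UB$ lie in $\cV_S^1$, so they scatter to free solutions. It remains to consider $\cR V$, which we do block by block.

A regular or threshold block lies in $L^2_tH^1_x$. So $\cR W\in\cV^1_S$ scatters, by \eqref{eq:Kato}. For a sound block, $W-e^{\mp it\Omega}\phi_W\to0$ for some $\phi_W$. By (V4), as applied in the proof of Lemma \ref{lem:R},
\[
\cR W-\frac{n\,e^{\mp it\Omega}\widehat\phi_W}{\pm\Omega-2\xi\cdot k}\longrightarrow0\quad\text{in }\HS .
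\]
Lemma \ref{lem:R} bounds $\sup_t\|\cR W\|_{\HS}$ by $C\log(2/h)$. Since $h^\delta\log(2/h)$ is bounded, we may sum over the blocks by dominated convergence. The total amplitudes are
\begin{equation}\label{eq:amp}
\phi_\pm=\lim_{T\to\infty}\frac1T\int_0^Te^{\pm it\Omega(|\nabla|)}\one_{|\nabla|<k_c}V(t)\,dt ,
\end{equation}
as one checks on each block. So $\phi:=\phi_+=\overline{\phi_-}$ is a bounded linear function of $V\in\cY_0$. This proves the first part of \eqref{eq:scat}.

For the second part, write $V=w\star(\rho[\one_\Lambda Q]+\rho[M])$. We have $w\star\rho[Q_\phi]=V_\phi$, because $D(\pm\Omega,r)=0$. The density of a free off-diagonal Hilbert--Schmidt solution tends to zero in $L^2$, by the Riemann--Lebesgue lemma in $\xi$ and dominated convergence in $k$. So \eqref{eq:dens} gives $w\star\rho[\one_\Lambda Q]-V_\phi\to0$ in $L^2$.

Each factor in $M$ is bounded in $H^1_xL^2_y$. Up to an error that tends to zero in $L^2$, and hence in $L^4_x$, its pointwise norm is bounded by those of a free Schr\"odinger wave and of free waves with dispersion $\pm\Omega$. These free waves tend to zero in $L^4_x$. For smooth data with frequencies away from $0$ and $k_c$ this follows from stationary phase, and in general it follows by density. Thus $\rho[M]\to0$ in $L^2$, and \eqref{eq:scat} is proved.

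Finally, assume (R) and take $Q_0=-\epsilon'|v\rangle\langle v|$, where $\|v\|_{L^2}=1$ in the usual norm and $\widehat v\ge0$ is smooth and supported in the open unit ball. Then $0\le\Pi+Q_0\le1$ for $0<\epsilon'\le1$. The source $S[0]$ is the density of the free evolution of $Q_0$. Taking the residue at $\omega=\Omega$, we find that the amplitude of $\Phi(0)$ has Fourier transform
\[
\frac{\hw(r)}{\partial_\omega D(\Omega,r)}\int\frac{Q_0(k,\xi)}{\Omega-2\xi\cdot k}\,d\xi .
\]
The integrand has one sign, so this is $\epsilon'$ times a fixed nonzero function. By \eqref{eq:contr}, $\|V-\Phi(0)\|_\cY\lesssim\epsilon'^2$. Hence $\phi\ne0$ for small $\epsilon'$, and by \eqref{eq:amp} the norm $\|V(t)\|_{L^2}$ cannot tend to zero.

Theorem \ref{thm:main} is thus reduced to the estimates of the next two sections.

\section{Estimates for the Schr\"odinger part}\label{sec:S}

\subsection{Response of the Fermi sea}

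\begin{lemma}\label{lem:R}
For a block $W$ of size $h$ and a rotation invariant symbol $|\sigma|\lesssim\one_\Lambda$,
\[
\|\cR_\sigma W\|_{\cX^1}\lesssim h^{1/20},\qquad \sup_t\|\cR_\sigma W(t)\|_{(\HS)^1}\lesssim\log(2/h).
\]
If $W\in L^2_{t,x}$, the same bounds hold for $\cR_\sigma^+W$.
\end{lemma}

\begin{proof}
Regular blocks are covered by \eqref{eq:Kato}. For the other blocks, $\xi_\pm$ are bounded on the relevant support. So a derivative only replaces $\sigma$ by a vector valued symbol of the same size, and we omit it. By symmetry we take $\omega>0$.

We begin with an observation about an arbitrary operator valued function $X$. After a Fourier transform in $y$, its left wave is a constant multiple of
\[
e^{ix\cdot\xi_--it|\xi_-|^2}\int e^{ik\cdot x}X(t,k,\xi_-+\tfrac k2)\,dk .
\]
The factor in front does not affect the norm in $L^2_{\xi_-}$, so it does not affect the $\cZ$ norm. We may therefore apply \eqref{eq:Z} to $X$, regarded as an $L^2_\xi$ valued wave with frequency variable $k$. The same holds for the right wave, since $X^*(k,\xi)=\overline{X(-k,\xi)}$.

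\emph{Sound blocks.} Let $b(\omega,k)=\sigma/(\omega-2\xi\cdot k)\in L^2_\xi$. On the disc $|\omega-\Omega|\le2\mu_J$ we have $|\omega-2\xi\cdot k|\ge\frac12(z+e-2\xi\cdot k)$. Away from $k_c$ we have $z\sim N$ and $|\Lambda_k|\lesssim N$, so $\|b\|^2_{L^2_\xi}\lesssim N^{-1}$. Near $k_c$, \eqref{eq:a} gives
\[
\|b\|_{L^2_\xi}^2\lesssim\int_0^{C}\frac{\eta\,d\eta}{(z+\eta)^2}\lesssim\log(2/h).
\]
By (V4), $\|bW\|_{\cV_\Omega}\lesssim\log(2/h)$. The function $bW$ solves the equation that defines $\cR_\sigma W$ and tends to zero at $-\infty$, so it equals $\cR_\sigma W$. If $W\in L^2_{t,x}$, it also tends to zero at $+\infty$ and equals $\cR_\sigma^+W$. Now \eqref{eq:Z} bounds both waves in $\cZ$ by $Ch^{1/10}\log(2/h)$.

\emph{Threshold blocks.} Here $|\omega-e(r)|\le C_1h$ on the support of $\widetilde W$. Write $\sigma=\sigma_1+\sigma_2$, where $\sigma_1$ is the restriction of $\sigma$ to $\{e-2\xi\cdot k>2C_1h\}$.

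On this set $|\omega-2\xi\cdot k|\ge\frac12(e-2\xi\cdot k)$. So both $\cR_{\sigma_1}$ and $\cR^+_{\sigma_1}$ act on $W$ as the multiplier $\sigma_1/(\omega-2\xi\cdot k)$. As above, its norm in $L^2_\xi$ is $O(\log(2/h))$. By (V2) the result has norm $O(\log(2/h))$ in $\cV_e$, and \eqref{eq:Z} applies.

On the support of $\sigma_2$ we have $|a_r|\lesssim h$, by \eqref{eq:a}. So \eqref{eq:Kato} bounds $\cR_{\sigma_2}W$ and $\cR^+_{\sigma_2}W$ in $\cV_S$ by $Ch^{1/2}\|W\|_{L^2_{t,x}}\lesssim1$. On this support, $|\xi_-|\le1$ and $2r-2\xi_-\cdot k=e-2\xi\cdot k=O(h)$. Hence
\[
|\xi_-|=1+O(h),\qquad |\xi_+|^2=|\xi_-|^2+2\xi\cdot k=(1+k_c)^2+O(h).
\]
The left and right waves are therefore Schr\"odinger waves with frequencies in shells of width $O(h)$. By \eqref{eq:Z} their $\cZ$ norms are $O(h^{1/10})$.
\end{proof}

For $V\in\cY_0$, the sum of the responses of its blocks converges uniformly in $\HS$ and tends to zero at $-\infty$. It is therefore $\cR_\sigma V$. Since $\Pi\cR$ and $\Pi^\perp\cR$ are also of the form $\cR_\sigma$, we obtain
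\begin{equation}\label{eq:RV}
\|\Pi\cR V\|_{\cX^1}+\|\Pi^\perp\cR V\|_{\cX^1}\lesssim\|V\|_\cY .
\end{equation}

\subsection{Trilinear estimates}
Let $\mathcal T$ be a bounded form on three Hilbert spaces, linear or antilinear in its first argument, linear in the second, and antilinear in the third.

\begin{lemma}\label{lem:tri}
Let $W$ be a block of size $h$. Assume that $W\in L^2_{t,x}$, or that $u_2$ has compact support in time. Then
\begin{align*}
\Big|\iint\mathcal T(W,u_1,u_2)\,dx\,dt\Big|&\lesssim h^{1/10}\|u_1\|_\cW\|u_2\|_\cW,\\
\Big|\iint\mathcal T(\nabla W,u_1,u_2)\,dx\,dt\Big|&\lesssim h^{1/10}\|u_1\|_{\cW^1}\|u_2\|_\cW .
\end{align*}
\end{lemma}

\begin{proof}
For regular blocks this is \eqref{eq:Holder}. For the others we use only \eqref{eq:block}, which also holds for $\nabla W$. The extra assumption makes all the integrals below absolutely convergent. Split $u_1$ and $u_2$ into fast and slow parts.

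If both are fast, put them in $L^{q_-}_xL^{8/3}_t$ and put $W$ in $L^{q_+}_xL^4_t$. If exactly one is slow, put it in $L^{q_+}_xL^4_t$ by \eqref{eq:Sch}, and put the other two factors in $L^{q_-}_xL^{8/3}_t$. H\"older's inequality gives the claim in both cases.

Suppose that both are slow. Their frequencies satisfy $|k_1|,|k_2|\le1/4$ and $|k_1-k_2|=r$, so $||k_1|^2-|k_2|^2|\le r/2$. Since $|\omega|\ge r$ on the support of $\widetilde W$, the integral vanishes if both waves have modulation $\ll N$. In the remaining terms, one wave has $L^2_{t,x}$ norm $\lesssim N^{-1/2}\|u_i\|_{\cV_S}$, by (V2). The other lies in $L^4_tL^6_x$, by Bernstein's inequality. We conclude with $\|W\|_{L^4_tL^3_x}\lesssim N^{1/2}h^{1/10}$.
\end{proof}

\subsection{Nonlinear estimates}

\begin{proposition}\label{prop:S}
If $V,V'\in\cY_0$ are small, then
\begin{gather*}
\|Q-\cR V\|_{\cV_S^1}\lesssim\|V\|_\cY^2,\qquad \|UA\|_{\cV_S^1}+\|UB\|_{\cV_S^1}\lesssim\epsilon^{1/2},\qquad \|S[V]\|_\cN\lesssim\epsilon+\|V\|_\cY^2,\\
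\|S[V]-S[V']\|_\cN\lesssim(\epsilon+\|V\|_\cY+\|V'\|_\cY)\|V-V'\|_\cY .
\end{gather*}
Here the kernels of $UA$ and $UB$ are regarded as $L^2_y$ valued waves.
\end{proposition}

\begin{proof}
Let $F$ be any of $[V,Q]$, $\nabla[V,Q]$ and $[V,Q]\nabla$. We use \eqref{eq:trace} and \eqref{eq:Leib}, and sum Lemma \ref{lem:tri} over the blocks of $V$. This gives, uniformly in $T$,
\begin{equation}\label{eq:F}
\Big|\int_0^T\langle F,Y\rangle_{\HS}\,dt\Big|\lesssim\|V\|_\cY\|Q\|_{\cX^1}\|Y\|_\cX .
\end{equation}
By (V3) and $\cV_S\subset\cX$, we get $\|\cI[V,Q]\|_{\cV^1_S}\lesssim\|V\|_\cY\|Q\|_{\cX^1}$. Together with \eqref{eq:RV}, this solves \eqref{eq:Q} by a Neumann series in $\cX^1$. The solution lies in $\cV_S([0,T])$ for every $T$, so it is the one in Lemma \ref{lem:local}. This proves the first bound. Since $\Pi$ is bounded on $\cV_S^1$, it also gives
\[
\|\Pi Q\|_{\cX^1}+\|\Pi^\perp Q\|_{\cX^1}\lesssim\|V\|_\cY .
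\]
The same argument for the equation $(i\partial_t+\Delta)u=Vu$ gives the bounds on $UA$ and $UB$.

Thus $\rho[M]$ is a sum of three terms $\pm\langle u_1,u_2\rangle_{L^2_y}$ with $\|u_1\|_{\cW^1}\|u_2\|_{\cW^1}\lesssim\epsilon+\|V\|_\cY^2$. Its norm in $L^2_tH^1_x$ is bounded by \eqref{eq:dens}. Its pairing with a block is bounded by Lemma \ref{lem:tri}.

For $\rho[Z]$, put $Z_T=\one_\Lambda\cI(\one_{[0,T]}F)$. Changing the order of integration gives
\begin{equation}\label{eq:dual}
\int\langle\rho[Z_T],W\rangle\,dt=(2\pi)^{-3}\int_0^T\langle F,\cR^+_{\one_\Lambda}W\rangle_{\HS}\,dt
\end{equation}
for $W\in L^2_{t,x}$ with compact support in time. By \eqref{eq:F} and \eqref{eq:Kato}, we get $\|\rho[Z_T]\|_{L^2_{t,x}}\lesssim\|V\|_\cY^2$, and \eqref{eq:dual} extends to all $W\in L^2_{t,x}$. As $T\to\infty$, the functions $\rho[Z_T]$ converge weakly to $\rho[\one_\Lambda\cI F]$.

The three choices of $F$ now give $\|\rho[Z]\|_{L^2_tH^1_x}\lesssim\|V\|_\cY^2$. If $W\in L^2_{t,x}$ is a block of size $h$, then \eqref{eq:dual}, \eqref{eq:F} and Lemma \ref{lem:R} bound its pairing with $\rho[Z]$ by $Ch^{1/20}\|V\|_\cY^2$. This proves the bound on $S[V]$.

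All the estimates used are multilinear. The Neumann series show that $V\mapsto(\Pi Q,\Pi^\perp Q)$ is Lipschitz with constant $O(1)$, and that $V\mapsto(UA,UB)$ is Lipschitz with constant $O(\epsilon^{1/2})$. The difference estimate follows.
\end{proof}

\section{Estimates for the sound part}\label{sec:sound}

\begin{proposition}\label{prop:sound}
Let $S\in\cN$ vanish for $t<0$. Then the solution of $D\widetilde V=\hw\,\widetilde S$ that vanishes for $t<0$ satisfies $\|V\|_\cY\lesssim\|S\|_\cN$.
\end{proposition}

\begin{proof}
Under (A) this follows from \eqref{eq:Penrose} and the Paley--Wiener theorem. Assume (R), and let $\|S\|_\cN=1$. For each $r\ne0,k_c$, Lemma \ref{lem:D} shows that $1/D$ is a bounded holomorphic function on $\Im\omega>0$, apart from simple poles at $\pm\Omega(r)$ when $r<k_c$. This defines $\widehat V(t,k)$ for almost every $k$.

Let $\varphi$ be smooth, supported in $[-1,1]$, and equal to $1$ on $[-\frac12,\frac12]$. Put
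\[
\zeta_{J,\pm}=\one_J(r)\,\varphi\Big(\frac{\omega\mp\Omega(r)}{\mu_J}\Big),\qquad \zeta=\sum_{J,\pm}\zeta_{J,\pm}.
\]
The supports of the $\zeta_{J,\pm}$ are disjoint.

\emph{Away from the sound branch.} On the support of $1-\zeta$ we have $|\hw/D|\lesssim d^{-1-\delta}$, by Lemma \ref{lem:D}(d). So the part of $(1-\zeta)\hw\widetilde S/D$ with $d>h_0$ is a bounded multiple of a regular block. Testing $S$ against threshold blocks gives
\[
\|\one_{d\le h}\widetilde S\|_{L^2}\lesssim h^{\frac12+\frac1{20}} .
\]
For each sign of $\omega$, the part with $h/2<d\le h$ is therefore $O(h^{1/20-\delta})$ times a threshold block of size $h$. Since $1/20>2\delta$, these parts are summable in $\cY$.

\emph{Near the sound branch.} We take the sign $+$. Let
\[
W_J(t)=-i\int_{-\infty}^te^{-i(t-s)\Omega}\,(\zeta_{J,+}S)(s)\,ds .
\]
The multiplier $\zeta_{J,+}$ convolves the profile with a Schwartz function, and $S$ vanishes for $t<0$. So the integrand and $W_J$ decay rapidly at $-\infty$.

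If $Y$ is a test function as in (V3), then $N^{1/2}\zeta_{J,+}Y$ is a bounded multiple of a sound block that lies in $L^2_{t,x}$. Hence
\[
\|W_J\|_{\cV_\Omega}\lesssim N^{-1/2}h^{1/20}.
\]
The function $W_J$ has modulation at most $\mu_J$. By Lemma \ref{lem:D}(c), the multiplier $\hw\,(\omega-\Omega)/D$ is holomorphic and $O(N)$ on $|\omega-\Omega|\le2\mu_J$. By (V4), it maps $W_J$ to $O(h^{1/20})$ times a sound block. These parts are also summable in $\cY$.

Let $V^\sharp$ be the sum of all the parts, so that $\|V^\sharp\|_\cY\lesssim1$. For $r>k_c$ we have $\widehat{V^\sharp}=\widehat V$ by construction. For almost every $k$ with $r<k_c$, the difference $\widehat{V^\sharp}-\widehat V$ is annihilated by $\partial_t^2+\Omega^2$. It is also square integrable near $t=-\infty$, so it vanishes. Thus $V=V^\sharp$.
\end{proof}

The proof of Theorem \ref{thm:main} is now complete.

\section{Proof of Theorem \ref{thm:HF}}\label{sec:HF}

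For a $2\times2$ matrix $\rho$, write $\rho^s=\frac12(\operatorname{tr}\rho)I$ and $\rho^a=\rho-\rho^s$. The potential in \eqref{eq:HF} is then $V=g\rho^s-g\rho^a$. We let rotations act on the space variables only.

The projection $\Pi$ commutes with the spin matrices. So the responses $\cR_\sigma$ act on each matrix entry separately, and Lemma \ref{lem:local} holds for Hermitian $V$. Equation \eqref{eq:V} becomes the pair
\begin{equation}\label{eq:channels}
D_g\,\widetilde{V^s}=g\,\widetilde{S[V]^s},\qquad D_{-g}\,\widetilde{V^a}=-g\,\widetilde{S[V]^a},
\end{equation}
where $D_{\pm g}$ is the dielectric function of $\hw\equiv\pm g$.

Let $0<|g|<4\pi^2$. Then $\hw\equiv|g|$ satisfies (R), and $\hw\equiv-|g|$ satisfies (A). Define $\cY$ and $\cN$ with matrix valued blocks for the sound branch of $|g|$, and let $\cY_0$ consist of the Hermitian elements that vanish for $t<0$.

Lemma \ref{lem:R} applies to each entry. Lemma \ref{lem:tri} was proved for arbitrary bounded forms, so it covers matrix products. Hence Proposition \ref{prop:S} holds with the same proof. Proposition \ref{prop:sound} solves each equation in \eqref{eq:channels}, and in the attractive channel it produces only a regular block. So \eqref{eq:contr} holds, and the rest of Section \ref{sec:iter} applies, with $V_\phi$ equal to $e^{-it\Omega}\phi$ plus its adjoint.

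Sound blocks occur only in the repulsive channel, which is $V^s$ if $g>0$ and $V^a$ if $g<0$. The example at the end of Section \ref{sec:iter}, with $v$ of spin up, has nonzero components in both channels. It gives $\phi\ne0$ for either sign of $g$.

Now let $|g|>4\pi^2$. In the attractive channel,
\[
D_{-|g|}(0,r)\longrightarrow1-\frac{|g|}{4\pi^2}<0\qquad\text{as }r\to0 .
\]
The function $\lambda\mapsto D_{-|g|}(i\lambda,r)$ is real and increases strictly to $1$. For each small $r$ it therefore has a unique zero $\lambda(r)>0$, which depends continuously on $r$. Take $\widehat\phi$ with values in this channel and with support in a small annulus. Then
\[
X(t,k,\xi)=\frac{n(k,\xi)\,e^{\lambda(r)t}\,\widehat\phi(k)}{i\lambda(r)-2\xi\cdot k}
\]
is a Hilbert--Schmidt solution of the linearized equation that grows exponentially. It is self-adjoint if $\phi(x)$ is Hermitian. \qed

\end{document}
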